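\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\sq}{\mathrm{sq}}

\begin{document}

\title[Central charge one without rationality]{Classification of Vertex Operator Algebras with Central Charge One without Rationality}
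\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every self-contragredient vertex operator algebra of CFT type and central charge one, other than $L(1,0)$, contains a primary vector whose weight is a positive square. This is the spectrum condition conjectured by F.~Xu. We deduce that a simple such algebra is completely reducible over the Virasoro algebra, or unitary, exactly when it is one of $V_L$, $V_L^+$, $V_{A_1}^{A_4}$, $V_{A_1}^{S_4}$, $V_{A_1}^{A_5}$, $M(1)$, $M(1)^+$, $L(1,0)$. We also give an equivalent condition on the character. Neither rationality nor $C_2$-cofiniteness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The known unitary vertex operator algebras of central charge one are the rank-one lattice algebras, their finite orbifolds, and three nonrational algebras: the Heisenberg algebra $M(1)$, its orbifold $M(1)^+$, and the Virasoro algebra $L(1,0)$. This list has long been expected to be complete. Strongly rational algebras were recently classified under each of three further assumptions: effective central charge one, by S.~Xu \cite{Xu}; positivity of the conformal weights of modules, by Gannon and Rayhaun \cite{GR}; and complete reducibility over $L(1,0)$, by Carpi, Gaudio and Giorgetti \cite{CGG}. All three proofs depend on modularity of the character.

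Without rationality, the classification in \cite{CGG} needs the \emph{spectrum condition}: unless the algebra is $L(1,0)$, it must contain $L(1,n^2)$ for some $n\ge1$. The condition comes from the work of F.~Xu on conformal nets \cite{FXu}, where it is conjectured to hold always; see also \cite{Carpi}. The unconditional classification of completely reducible algebras is \cite[Conjecture~3.4]{GR}. For related work on unitary full conformal field theories, see \cite{EL}.

This paper proves both conjectures and weakens the hypothesis of complete reducibility. For a vertex operator algebra $V$ of CFT type and central charge one, define integers $N_j$ and $m_n$ by
\[
\prod_{k\ge1}(1-q^k)\sum_{j\ge0}(\dim V_j)q^j=\sum_{j\ge0}N_jq^j,
\qquad m_n=\sum_{r=0}^nN_{r^2}.
\]
Thus $m_n$ is the composition multiplicity of $L(1,n^2)$ in $V$. The main result is as follows.

\begin{thm}\label{thm:main}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type with central charge one. The following are equivalent.
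\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.4em]
\item $V$ is isomorphic to one of
\[
V_L,\quad V_L^+,\quad V_{A_1}^{A_4},\quad V_{A_1}^{S_4},\quad V_{A_1}^{A_5},\quad M(1),\quad M(1)^+,\quad L(1,0),
\]
where $L$ is a positive-definite even lattice of rank one.
\item $V$ is unitary.
\item $V$ is completely reducible as an $L(1,0)$-module.
\item Either $V$ has no primary vector of positive square weight, or it has a nonisotropic one that generates an irreducible Virasoro module.
\item Either $m_{n+1}\le1$ for the least $n\ge1$ with $m_n\ne0$ (an empty condition if there is no such $n$), or $m_1\ne0$ and $N_2=0$.
\end{enumerate}
\end{thm}

Condition (v) involves only the character. The hypotheses of \cite{Xu} imply it, so Theorem~\ref{thm:main} contains the main theorem of that paper; see Corollary~\ref{cor:rational}. Some condition is necessary: if $L'$ is a positive-definite even lattice of rank $23$, then $L(-\frac{22}5,0)^{\otimes5}\otimes V_{L'}$ is strongly rational of central charge one.

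The principal new step is the following theorem, which assumes neither simplicity nor positivity.

\begin{thm}\label{thm:spectrum}
Let $V\ne L(1,0)$ be a self-contragredient vertex operator algebra of CFT type with central charge one. Then $V$ contains a primary vector of weight $n^2$ for some integer $n\ge1$.
\end{thm}

\begin{cor}\label{cor:nets}
Every irreducible conformal net with central charge one satisfies the spectrum condition, and is the net of one of the algebras in Theorem~\ref{thm:main}\textnormal{(i)}.
\end{cor}

The proof of Theorem~\ref{thm:spectrum} is arithmetic. The four-point function of a primary vector is a rational function, so its coefficients have bounded denominators. It is also a sum of conformal blocks, and a block has poles when its internal weight is a quarter of a square. Modulo a prime $\ell$, a nonsquare weight $\Delta$ can look like such a weight. The resulting denominators have to be cancelled by a block of higher weight, whose denominators have to be cancelled in turn. We follow this process from $\Delta$ until it reaches a perfect square, where by assumption no block is available. To separate this sequence from all other weights, we expand the blocks over pairs of partitions and sort the terms by their residues modulo $\ell$.

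Several ingredients are known. The expansion over pairs of partitions is the $c=1$ case of the AGT formula \cite{AFLT,BB}; we include a short proof based on Kerov's transition measure \cite{Kerov}. The quadratic form in Lemma~\ref{lem:count} is the weight of a multipartition \cite{Fayers}. Playing bounded denominators against an operation at $\ell$ is in the spirit of Serre and Stark \cite{SS}. The passage from one irreducible summand to a polyhedral or Heisenberg orbifold refines the square-core and first-singular-vector arguments of \cite{Xu}.

Section~\ref{sec:conv} fixes conventions and states the results that we quote. Section~\ref{sec:chains} develops the block expansion, and Section~\ref{sec:denom} computes its denominators. Section~\ref{sec:spectrum} proves Theorem~\ref{thm:spectrum}, and Section~\ref{sec:final} proves Theorem~\ref{thm:main} and the corollaries.

\section{Conventions and cited results}\label{sec:conv}

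\subsection{The invariant form and the nonsquare weights}

Throughout, $V$ is self-contragredient, of CFT type, and of central charge one. It has a nondegenerate symmetric invariant form with $(\one,\one)=1$, for which $L_n$ is adjoint to $L_{-n}$, and $L_1V_1=0$ \cite{Li}. Let $P_j$ be the space of primary vectors of weight $j$.

For an integer $j\ge0$, the Verma module of central charge one and weight $j$ is irreducible unless $j$ is a square. If $j=n^2$, its nonzero submodules are the Verma modules of weights $r^2$, $r\ge n$; see \cite{KR}.

\begin{lem}\label{lem:split}
There is an orthogonal decomposition of Virasoro modules
\[
V=L(1,0)\perp V^{\sq}\perp\bigoplus_{j\text{ \rm nonsquare}}L(1,j)\otimes P_j,
\]
in which every composition factor of $V^{\sq}$ is some $L(1,n^2)$ with $n\ge1$. In particular, $\dim P_j=N_j$ for nonsquare $j$.
\end{lem}

\begin{proof}
The space $P_j$ is the orthogonal complement in $V_j$ of $\sum_{k>0}L_{-k}V_{j-k}$. The submodule generated by the vectors of weight less than $j$ is filtered by highest-weight modules of smaller integral weights. If $j$ is not a square, none of these has $L(1,j)$ as a subquotient, so this submodule meets $P_j$ trivially. Hence the form is nondegenerate on $P_j$, and on the submodule $L(1,j)\otimes P_j$ that it generates.

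Let $V^{\sq}$ be the orthogonal complement of these submodules and of $L(1,0)$. Its primary vectors all have positive square weights. By nondegeneracy it is filtered by highest-weight modules of such weights.
\end{proof}

\subsection{Extensions of \texorpdfstring{$L(1,0)$}{L(1,0)}}

The results in this subsection are used only in Section~\ref{sec:final}. Put $G=\operatorname{PSL}_2(\C)=\operatorname{Aut}(V_{A_1})$.

\begin{thm}[{\cite[Theorem~1.3]{CGG}}]\label{thm:CGG}
Suppose that $V$ is simple and is a direct sum of irreducible $L(1,0)$-modules, one of which is $L(1,n^2)$ with $n\ge1$. Then $V$ is one of the algebras in Theorem~\ref{thm:main}\textnormal{(i)}.
\end{thm}

In \cite{CGG} this is stated assuming that $V_{A_1}^{A_5}$ is strongly rational, which is proved in \cite{XuA5}.

\begin{prop}[{\cite[Sections~3 and~4]{Xu}}]\label{prop:core}
There is a symmetric monoidal equivalence between rational $G$-modules and direct sums of the modules $L(1,n^2)$. Suppose that $V$ has a submodule isomorphic to $L(1,n^2)$, and let $E$ be the corresponding irreducible $G$-module, of dimension $2n+1$. This submodule and $L(1,0)$ generate a subalgebra of $V$ that corresponds to a commutative $G$-algebra $\mathcal B$ generated by $E$. If $\mathcal B$ contains $\C[G/H]$ as a $G$-subalgebra, with $H$ reductive, then $V$ contains $V_{A_1}^H$ as a conformal subalgebra.
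\end{prop}

\begin{prop}\label{prop:orbifolds}
The following statements hold.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.4em]
\item For finite $H\le G$, the algebra $V_{A_1}^H$ is strongly rational \cite{CM,XuA5}, and each of its irreducible modules occurs in a twisted $V_{A_1}$-module \cite{DRX}.
\item The Zhu algebra of $M(1)^+$ is generated by $x=[\omega]$ and an element $y$. These commute, and $y+x-4x^2$ is annihilated by each of
\[
(x-1)(x-\tfrac1{16})(x-\tfrac9{16}),\qquad 70y+908x^2-515x+27.
\]
The irreducible $M(1)^+$-modules with integral weights are $M(1)^\pm$ and Fock modules \cite{DN}.
\item A grading-restricted $M(1)^+$-module generated by a one-dimensional top space of nonzero weight is irreducible \cite[Theorem~3.8]{ALY}.
\end{enumerate}
\end{prop}

\section{Chains and pairs of partitions}\label{sec:chains}

In Sections~\ref{sec:chains}--\ref{sec:spectrum}, $h$ is a positive nonsquare integer and $p=\sqrt h$.

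\subsection{Fock modules and chains}

Let $\alpha_n$ and $\beta_n$ generate two commuting Heisenberg algebras, with $[\alpha_m,\alpha_n]=[\beta_m,\beta_n]=m\delta_{m+n,0}$. Let $\F_\sigma$ be the Fock module on which $\alpha_0=\sigma$ and $\beta_0=-\sigma$. Put $J=\alpha+\beta$, $K=\alpha-\beta$, and
\[
L_n=\tfrac14\sum_i{:}K_iK_{n-i}{:},\qquad \sL_n=L_n+\tfrac14\sum_i{:}J_iJ_{n-i}{:}.
\]
The $L_n$ have central charge one. Let $\sH$ be the Heisenberg vertex operator algebra generated by $J$, and put $\sA=L(1,0)\otimes\sH\subset\F_0$. For nonsquare $j$, comparison of characters gives $\F_{\sqrt j}\cong L(1,j)\otimes\sH$.

Products of Schur functions form an orthonormal basis $|X\rangle$ of $\F_\sigma$, indexed by pairs of partitions $X=(\lambda^+,\lambda^-)$. The vector $|X\rangle$ has $\sL_0$-weight $\sigma^2+|X|$. The box in row $i$ and column $j$ of $\lambda^\pm$ has \emph{content} $\pm\sigma+j-i$, and we denote boxes by their contents. Define the signed measure
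\begin{equation}\label{eq:nu}
\nu_X=\delta_\sigma+\delta_{-\sigma}+\sum_{x\in X}(\delta_{x+1}-2\delta_x+\delta_{x-1})
=\sum_{x\text{ addable}}\delta_x-\sum_{x\text{ removable}}\delta_x .
\end{equation}

Under the boson--fermion correspondence \cite{KR}, $|X\rangle$ has particles of species $\pm$ at the sites $\pm\sigma+\lambda^\pm_i-i+\frac12$, $i\ge1$. The multiset of occupied sites and the measure $\nu_X$ determine each other. For $k\ge1$, the operators $J_k$ and $\sL_k$ move one particle from $y$ to $y-k$, with coefficients $1$ and $y-k/2$ respectively.

\begin{defi}
Let $\epsilon\in\C$. Consider an $\sA$-module with $J_0=0$ and weights in $\epsilon+\Z_{\ge0}$. Suppose that it has a symmetric bilinear form, possibly degenerate, for which $J_k,\sL_k$ are adjoint to $J_{-k},\sL_{-k}$. An \emph{$\epsilon$-chain} is a formal sum $\Psi=\sum_{n\ge0}\Psi_n$, with $\Psi_n$ of weight $n+\epsilon$, such that
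\begin{equation}\label{eq:chain}
J_k\Psi=2p\Psi,\qquad \sL_k\Psi=\bigl(\sL_0+2(k-1)h\bigr)\Psi\qquad(k\ge1).
\end{equation}
Its \emph{series} is $\sum_n(\Psi_n,\Psi_n)z^n$.
\end{defi}

The lowest nonzero term of a chain is a singular vector. Hence a chain in an irreducible highest-weight module is determined by its component on the highest-weight line.

\begin{lem}\label{lem:explicit}
For $2\sigma\notin\Z$ there are numbers $c_X=c_X(\sigma)$ with $c_\emptyset=1$ and
\begin{equation}\label{eq:rec}
c_{X+x}=c_X\,x(x+2p)\,\frac{\prod_{y\text{ \rm removable}}(x-y)}{\prod_{y\text{ \rm addable},\,y\ne x}(x-y)}
\end{equation}
for each addable box $x$ of $X$. The sum $\Psi^\sigma=\sum_Xc_X|X\rangle$ satisfies \eqref{eq:chain}.
\end{lem}

\begin{proof}
Put $Y_X(u)=\prod_y(u-y)^{\nu_X(y)}$. The factor in \eqref{eq:rec} is the residue of $u(u+2p)/Y_X(u)$ at $x$. By \eqref{eq:nu}, adding $x$ multiplies the factor for another addable box $x'$ by $(1-(x-x')^{-2})^{-1}$. This is symmetric in $x$ and $x'$, so $c_X$ does not depend on the order in which boxes are added.

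Define $D_r|X\rangle=\sum_{x\text{ removable}}x^r|X-x\rangle$ and $S|X\rangle=(\sum_{x\in X}x)|X\rangle$. The fermionic description gives $J_1=D_0$, $\sL_1=D_1$ and $2\sL_2=[D_0,D_2]$. Also $[D_0,S]=D_1$. By \eqref{eq:nu},
\[
\frac{u(u+2p)}{Y_X(u)}=1+2p\,u^{-1}+\sL_0u^{-2}+(2p\sL_0+2S)u^{-3}+\cdots,
\]
where $\sL_0$ and $S$ stand for their eigenvalues on $|X\rangle$. Multiplying by $u^r$ and summing the residues gives, for $\Psi=\Psi^\sigma$,
\[
D_0\Psi=2p\Psi,\qquad D_1\Psi=\sL_0\Psi,\qquad D_2\Psi=(2p\sL_0+2S)\Psi.
\]
Therefore
\[
2\sL_2\Psi=[D_0,2p\sL_0+2S]\Psi=(2pD_0+2D_1)\Psi=(4h+2\sL_0)\Psi.
\]
The other relations in \eqref{eq:chain} follow by taking commutators with $\sL_1$.
\end{proof}

\begin{lem}\label{lem:count}
Let $I$ be $\Z$ or $\Z/\ell$, with $\ell$ odd. Label all contents by elements of $I$, compatibly with adding $1$. Let $b_i$ be the number of boxes of $X$ with label $i$, and let $w,\nu$ be the measures on $I$ induced by $\nu_\emptyset,\nu_X$. In the product for $c_X$ given by \eqref{eq:rec}, count the factors $x-y$ whose two labels agree, positively in the denominator and negatively in the numerator. The total is
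\[
Q=\sum_iw_ib_i-\tfrac12\sum_i(b_i-b_{i+1})^2=\tfrac12\sum_ib_i(w_i+\nu_i).
\]
Moreover, the rational function $c_X(\sigma)$ is regular at every integer.
\end{lem}

\begin{proof}
By \eqref{eq:nu}, $\nu_i=w_i+b_{i+1}-2b_i+b_{i-1}$, so the two expressions agree. Adding a box with label $i$ increases both $Q$ and the count by $\nu_i-1$.

Let $r\in\Z$, and label each content by its value at $\sigma=r$. The order of $c_X$ at $r$ is then $b_0-Q$. Put $d_i=b_i-b_{i+1}$, so that $b_j=\frac12(\sum_{i\ge j}d_i-\sum_{i<j}d_i)$. It follows that $b_0-b_r-b_{-r}=\frac12\sum_i\pm d_i$ for suitable signs. Hence $b_0-Q=\frac12\sum_i(d_i^2\pm d_i)\ge0$.
\end{proof}

Thus $\Psi^\sigma$ is defined and satisfies \eqref{eq:chain} also for $\sigma\in\Z$.

\subsection{Integral commuting operators}

\begin{lem}\label{lem:transfer}
There are operators $\sP_k$, $k\ge0$, on $\sA$-modules with the following properties.
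\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.4em]
\item On $\F_\sigma$ one has $\sP_k|X\rangle=(\int u^k\,d\nu_X)|X\rangle$.
\item Let $R\subset\C$ be a ring containing $\frac12,p,\epsilon$, and let $\Phi$ be a polynomial over $R$ in the $\sP_k$. For each $n$ there are $r_0,\dots,r_n\in R$ such that every $\epsilon$-chain satisfies $(\Psi_n,\Phi\Psi_n)=\sum_jr_j(\Psi_j,\Psi_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
With $y=e^t-1$, define $\pi_k\in\F_0$ by
\begin{align*}
\sum_k\pi_k\frac{t^k}{k!}
&=\exp\Bigl(\sum_{n\ge1}\frac{y^n}n\alpha_{-n}\Bigr)\one+\exp\Bigl(\sum_{n\ge1}\frac{y^n}n\beta_{-n}\Bigr)\one\\
&=2\exp\Bigl(\sum_{n\ge1}\frac{y^n}{2n}J_{-n}\Bigr)C(y),
\qquad C(y)=\cosh\Bigl(\sum_{n\ge1}\frac{y^n}{2n}K_{-n}\Bigr)\one.
\end{align*}
Let $\sP_k$ be the zero mode of $\pi_k$. By the boson--fermion correspondence, the zero mode of the first line is $e^{t/2}-e^{-t/2}$ times the sum of $e^{t\xi}$ over the occupied sites $\xi$; see \cite[Section~2]{OP}. This equals $\int e^{tu}d\nu_X$, which proves (i).

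We claim that $\pi_k$ is a $\Z[\frac12]$-combination of monomials in the $L_{-n}$ and $J_{-n}$ applied to $\one$. Series $\sum f_kt^k/k!$ with $f_k$ in a given ring are closed under products, and under exponentials when $f_0=0$. The series $y^n/n$ has this form over $\Z$. So the coefficients of $t^k/k!$ in both factors of the second line are polynomials over $\Z[\frac12]$ in the $J_{-n}$ and the $K_{-n}$, respectively.

A direct computation gives $y^2C''=\sum_{n\ge1}y^nL_{-n}C$, and $C=\one+O(y^2)$. Hence the coefficients of $C$ are rational combinations of the ordered monomials $L_{-n_1}\cdots L_{-n_r}\one$ with $n_i\ge2$. As polynomials in the $K_{-n}$, these have as top-degree parts the corresponding monomials in $\frac14\sum_{i=1}^{n-1}K_{-i}K_{i-n}$, $n\ge2$. These quadratic forms are algebraically independent modulo every odd prime, since the $n$th one is the first to involve $K_{1-n}$. Thus the ordered monomials stay linearly independent modulo every odd prime, and the claim follows.

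By the iterate formula, $\Phi$ therefore acts in weight $n+\epsilon$ as a polynomial over $R$ in the $J_i$ and $\sL_i$, independent of the module. The structure constants of these operators lie in $\Z[\frac12]$. So we may write this polynomial as an $R$-combination of terms $u_-\sL_0^ru_+$ of degree zero, with $u_\pm$ monomials in the positive or negative modes. Move $u_-$ across the form and apply \eqref{eq:chain} on both sides. This proves (ii).
\end{proof}

\subsection{The block expansion}

Fix a transcendental number $\epsilon\in\C$. For $j\ge0$, put $\sigma_j=\sqrt{j+\epsilon}$ and
\[
B_j^\epsilon=\sum_Xc_X(\sigma_j)^2z^{j+|X|}=z^j+\cdots.
\]
This is the series of the $\epsilon$-chain $\Psi^{\sigma_j}$. Exchanging the two partitions shows that it is even in $\sigma_j$. Transposing both then shows that it is even in $p$. So its coefficients lie in $\Q(\epsilon)$, and they are regular at $0$ by Lemma~\ref{lem:count}. We write $B_j^0$ for the value at $0$.

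Every $Z\in\Q[[z]]$ has a unique expansion
\begin{equation}\label{eq:expansion}
Z=\sum_{j\ge0}a_jB_j^\epsilon,\qquad a_j\in\Q(\epsilon),
\end{equation}
and each $a_j$ is regular at $0$. Thus $Z$ is the series of the chain $\sum_j\Psi^{\sigma_j}$ in $\bigoplus_j\F_{\sigma_j}$, where the form on the $j$th summand is multiplied by $a_j$.

For a nonarchimedean valuation $v$ on $\C$, we write $\OO$ and $\mm$ for its ring and maximal ideal, and a bar for reduction modulo $\mm$. Valuations on subfields always extend to $\C$.

\begin{lem}\label{lem:local}
Suppose that $\OO$ contains $\frac12$, $\epsilon$ and the coefficients of $Z$. Let $\mathcal C_n$ be the set of pairs $(j,X)$, with $|X\rangle\in\F_{\sigma_j}$ and $j+|X|=n$, such that $\bar\nu_X\equiv\delta_{\bar\sigma_n}+\delta_{-\bar\sigma_n}$ modulo the residue characteristic. Then
\[
\sum_{(j,X)\in\mathcal C_n}a_jc_X(\sigma_j)^2\in\OO.
\]
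\end{lem}

\begin{proof}
Let $\xi\in\mathcal C_n$, and let $\xi'$ be a pair with $j+|X|=n$ outside $\mathcal C_n$. By the Vandermonde determinant, the eigenvalues of some $\sP_k$ on $\xi$ and $\xi'$ differ by a unit. So a linear polynomial in $\sP_k$ over $\OO$ equals $1$ on $\xi$ and $0$ on $\xi'$. Let $\Phi_\xi$ be the product of these polynomials over the finitely many $\xi'$. Then $\Phi=1-\prod_\xi(1-\Phi_\xi)$ is the projection onto $\mathcal C_n$. Apply Lemma~\ref{lem:transfer}(ii).
\end{proof}

\begin{lem}\label{lem:poles}
Every pole of $a_n$ is nonzero and has the form $t^2/4-n$ for an integer $t$ with $0<t\le n+1$.
\end{lem}

\begin{proof}
Let $\epsilon_0$ be a pole. We have seen that $\epsilon_0\ne0$. Choose $v$ trivial on $\overline\Q$ with $v(\epsilon-\epsilon_0)>0$. Since $a_n\notin\OO$, Lemma~\ref{lem:local} gives $(j,X)\in\mathcal C_n$ with $j<n$.

The measure of $\lambda^\pm$ has total mass one and reduces to a measure on $\pm\bar\sigma_j+\Z$. So $\pm\bar\sigma_j=\bar\sigma_n-r$ for some $r\in\Z$. If $2\bar\sigma_n\notin\Z$, the two cosets are distinct. Then each partition has only one addable box, so $X=\emptyset$, which is false. Hence $t=2\bar\sigma_n$ is an integer, and we may take $t\ge0$. Now $r(t-r)=n-j$ lies in $[1,n]$. This gives $0<r<t$ and $t-1\le n$.
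\end{proof}

Consider a $0$-chain $\Psi$ in an orthogonal sum of modules $\F_{\sqrt j}$ with rescaled forms. Let $\Pi_n$ be the projection onto the span of the $|X\rangle$ with $\nu_X=\delta_{\sqrt n}+\delta_{-\sqrt n}$. In weight $n$ it is a fixed polynomial in the $\sP_k$. By Lemma~\ref{lem:transfer}(ii), the \emph{mass}
\[
\Lambda_n(Z):=(\Psi_n,\Pi_n\Psi_n)
\]
depends only on the series $Z$ of $\Psi$. If $n$ is not a square, only $(j,X)=(n,\emptyset)$ contributes. If $n$ is a square, only squares $j$ contribute. Setting $\epsilon=0$ in \eqref{eq:expansion} gives
\begin{equation}\label{eq:mass}
\begin{aligned}
\Lambda_n(Z)&=a_n(0)\qquad(n\text{ nonsquare}),\\
\Lambda_{M^2}(Z)&=\sum_{r=0}^Ma_{r^2}(0)\sum_{\nu_X=\delta_M+\delta_{-M}}c_X(r)^2 .
\end{aligned}
\end{equation}

\subsection{The vacuum block}

For a partition $\lambda$, let $d(\lambda)$ be the length of its diagonal, and put
\[
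\kappa_\lambda=\prod_{(i,j)\in\lambda}\frac{2p+j-i}{\operatorname{hook}(i,j)}.
\]

\begin{lem}\label{lem:vacuum}
One has $\sum_\lambda\kappa_\lambda^2z^{|\lambda|}=(1-z)^{-4h}$. There is a $0$-chain in $\sA$ with $\Psi_0=\one$, and its series $B^{\vac}$ satisfies
\[
B^{\vac}=\sum_\lambda\frac{\kappa_\lambda^2}{d(\lambda)+1}z^{|\lambda|}\in\Q[[z]],
\qquad
\Lambda_{M^2}(B^{\vac})=\frac{\kappa_{(M^M)}^2}{M+1}.
\]
\end{lem}

\begin{proof}
The Cauchy identity and the hook-content formula give
\[
\Theta:=\exp\Bigl(2p\sum_{n\ge1}\frac{\alpha_{-n}}n\Bigr)\one=\sum_\lambda\kappa_\lambda|\lambda,\emptyset\rangle .
\]
Since $\alpha_k\Theta=2p\Theta$ for $k\ge1$, this is a $0$-chain, with series $(1-z)^{-4h}$.

The module $\F_0$ lies in $V_{A_1}\otimes\sH$, the charge-zero space of the two fermions. There $\mathfrak{sl}_2$ acts by changing the species of a particle without moving it. This action commutes with $\sA$, and its invariants are $\sA$. So the required chain is the orthogonal projection of $\Theta$ onto the invariants.

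With $d=d(\lambda)$, the state $|\lambda,\emptyset\rangle$ has $2d$ singly occupied sites, $d$ of each species. The states with the same multiset of sites span $(\C^2)^{\otimes2d}$. In this space $|\lambda,\emptyset\rangle$ is, up to sign and order of the factors, the tensor product of a highest and a lowest unit vector in $\operatorname{Sym}^d\C^2\otimes\operatorname{Sym}^d\C^2$. Its invariant part therefore has squared norm $1/(d+1)$.

Different $\lambda$ give different multisets, and the measure $\delta_M+\delta_{-M}$ corresponds to the square $\lambda=(M^M)$. This proves both formulas. Transposition shows that $B^{\vac}$ is even in $p$.
\end{proof}

\section{The denominators of the square masses}\label{sec:denom}

\begin{prop}\label{prop:denom}
Let $Z\in\Q[[z]]$ have bounded denominators. Suppose that $a_\Delta(0)\ne0$ for a positive nonsquare integer $\Delta$. Let $\ell$ be a sufficiently large prime such that $\Delta$ is a square modulo $\ell$ and $h$ is not. Then there is an integer $M$ with $0<M<\ell/4$ for which $\Lambda_{M^2}(Z)$ is not $\ell$-integral.
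\end{prop}

The proof occupies the rest of this section. Choose $v$ so that $v(\ell)=1$ and $\epsilon/\ell$ is a unit whose residue is transcendental over $\FF_\ell$. Then $v(\sum f_i\epsilon^i)=\min_i(v(f_i)+i)$ for $f_i\in\overline\Q$. Factoring the denominator of a rational function $f\in\overline\Q(\epsilon)$ into linear factors shows that
\begin{equation}\label{eq:max}
v(f(0))\ge v(f)\quad\text{if every pole $\epsilon_0$ of $f$ has $v(\epsilon_0)\le1$}.
\end{equation}
We take $\ell$ so large that $\ell>4\Delta^2$, that $Z\in\OO[[z]]$, and that $a_\Delta(0)$ is a unit congruent to $a_\Delta$ modulo $\mm$. This is possible because $a_\Delta$ is a fixed rational function, regular and nonzero at $0$.

\subsection{The region of weights}

An integer that is a square modulo $\ell$, zero included, is uniquely of the form $s^2-k\ell$ with $0\le s<\ell/2$ and $k\in\Z$. Write
\[
\Delta=s_0^2-k_0\ell,\qquad t_0=\ell-2s_0,\qquad M=s_0-k_0 .
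\]
Both $s_0^2-\Delta$ and $t_0^2-4\Delta$ are nonzero multiples of $\ell$, and are therefore positive. Hence $k_0\ge1$ and $s_0,t_0>\sqrt\ell>2\Delta$. Since $\ell M=(\ell^2-t_0^2)/4+\Delta$, we have $0<M<\ell/4$.

Let $\mathcal T$ be the set of integers $n=s^2-k\ell$ with $0\le n\le M^2$, $k\ge0$ and $s-k\le M$.

\begin{lem}\label{lem:top}
Every $n=s^2-k\ell\in\mathcal T$ has $k\le k_0$, with equality only for $n=\Delta$.
\end{lem}

\begin{proof}
Suppose that $k\ge k_0$. Then $s^2\ge s_0^2-\Delta>(s_0-1)^2$, so $s\ge s_0$. If $s=s_0$, then $n=\Delta-(k-k_0)\ell$, which forces $k=k_0$. If $s>s_0$, then $k\ge k_0+s-s_0$, and
\[
n\le\Delta-(s-s_0)(\ell-s-s_0)<\Delta-t_0/2<0.\qedhere
\]
\end{proof}

\subsection{A triangular system}

For $n\in\mathcal T$ put $T_{jn}=\sum_{X:(j,X)\in\mathcal C_n}c_X(\sigma_j)^2$. Then $T_{nn}=1$, and Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:system}
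a_n+\sum_{j<n}a_jT_{jn}\in\OO .
\end{equation}

\begin{lem}\label{lem:valuation}
Let $n=s^2-k\ell\in\mathcal T$ and $(j,X)\in\mathcal C_n$. Then $j=s'^2-k'\ell\in\mathcal T$, with $k'\ge k$ and $s'-k'\le s-k$. The number of boxes of $X$ with residue $i$, where $|i|<\ell/2$, is
\begin{equation}\label{eq:boxes}
b_i=\max(|i|,s)-\max(|i|,s')+k'-k,
\end{equation}
and $v(c_X(\sigma_j))=k-k'$.
\end{lem}

\begin{proof}
A partition with $r$ removable boxes has size at least $r^2/2$. So $X$ has at most $2M$ removable boxes and at most $2M+2$ addable boxes. Since $2M+2<\ell$, the congruence defining $\mathcal C_n$ is an equality $\bar\nu_X=\delta_s+\delta_{-s}$. Each partition contributes total mass one to its coset $\pm\bar\sigma_j+\FF_\ell$. Hence $\bar\sigma_j\in\FF_\ell$, and we may write $j=s'^2-k'\ell$.

By \eqref{eq:nu}, the second difference of $b$ on $\Z/\ell$ is $\delta_s+\delta_{-s}-\delta_{s'}-\delta_{-s'}$. The function $\max(|i|,s)-\max(|i|,s')$ has the same second difference, so it differs from $b$ by a constant $C$. Summing over $i$ gives $n-j=s^2-s'^2+C\ell$, whence $C=k'-k$. The two inequalities follow from $b_{(\ell-1)/2}\ge0$ and $b_0\ge0$. Lemma~\ref{lem:count} now gives
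\begin{equation}\label{eq:Q}
Q=b_s+b_{s'}=s-s'+2C,\qquad b_0-Q=-C.
\end{equation}

Consider the factors in \eqref{eq:rec}. Each $x+2p$ is a unit, because $\bar p\notin\FF_\ell$. A difference within one partition is a nonzero integer of absolute value at most $M^2<\ell^2$. The remaining factors have the form $\pm(r+e\sigma_j)$ with $r\in\Z$ and $e\in\{1,2\}$, and
\[
v\bigl((r+e\sigma_j)(r-e\sigma_j)\bigr)=v(r^2-e^2j-e^2\epsilon)\in\{0,1\}.
\]
If $s'>0$, one of the two factors on the left is a unit. Thus every nonunit factor in \eqref{eq:rec} has valuation exactly one, and $v(c_X)=b_0-Q=-C$.

If $s'=0$, then $j=-k'\ell\ge0$ forces $j=k'=k=0$. By \eqref{eq:boxes}, no box has residue $\pm s$. The integer parts of all contents therefore lie in $(-s,s)$, and $s\le M$. So the only nonunit factors are $\pm\sigma_0$ and $\pm2\sigma_0$, all of valuation $\frac12$. Hence $v(c_X)=\frac12(b_0-Q)=0$.
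\end{proof}

Call $n=s^2-k\ell\in\mathcal T$ a \emph{boundary weight} if $s-k=M$. Lemmas~\ref{lem:top} and~\ref{lem:valuation}, with induction on $n$ in \eqref{eq:system}, give
\begin{equation}\label{eq:bounds}
v(a_n)\ge
\begin{cases}
-2(k_0-k),&\text{if $n$ is a boundary weight},\\
-2(k_0-k)+2,&\text{otherwise}.
\end{cases}
\end{equation}
For the second line, note that if $n$ is not a boundary weight, then no $j$ contributing to \eqref{eq:system} is one, and all these weights have $k'\le k_0-1$.

\subsection{The boundary weights}

For $0\le i\le k_0$, put
\[
n_i=(s_0-i)^2-(k_0-i)\ell,\qquad \mu_i=\frac{t_0}2+i,\qquad \eta=\epsilon+\ell\Bigl(M-\frac\ell4\Bigr).
\]
The $n_i$ are the boundary weights, with $n_0=\Delta$ and $n_{k_0}=M^2$. Each $2\mu_i$ is an odd integer in $(0,\ell)$. We have $n_i+\epsilon=\mu_i^2+\eta$ and $v(\eta)=v(\eta(0))=1$. Choose the sign of the square root so that
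\[
\sigma_{n_i}=\mu_i+\xi_i,\qquad 2\xi_i\in\frac\eta{\mu_i}(1+\mm).
\]

\begin{lem}\label{lem:leading}
There are units $\Gamma_0=1,\Gamma_1,\dots,\Gamma_{k_0}$ of $\OO$, lying in $\Q(p)$, such that for $i\le j$
\[
T_{n_in_j}\in\binom{2\mu_j}{j-i}\Bigl(\frac{\mu_i}\eta\Bigr)^{2(j-i)}\frac{\Gamma_j}{\Gamma_i}\,(1+\mm).
\]
\end{lem}

\begin{proof}
Round each content to an element of $\Z+\frac12$ by setting $\xi_i=0$. Let $(n_i,X)\in\mathcal C_{n_j}$. By \eqref{eq:boxes} and \eqref{eq:Q}, $b_0=0$ and $Q=j-i$. Since no box has residue $0$, all rounded contents lie in $(-\ell/2,\ell/2)$, where they are determined by their residues. So \eqref{eq:boxes} says that $X$ has
\begin{equation}\label{eq:rounded}
\max(|x|,\mu_j)-\max(|x|,\mu_i)
\end{equation}
boxes of rounded content $x$. Equivalently, the rounded measure of $X$ is $\delta_{\mu_j}+\delta_{-\mu_j}$. Conversely, every $X$ with this rounded measure gives an element of $\mathcal C_{n_j}$.

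In terms of particles, the sites below $-\mu_j$ are doubly occupied, and the $2\mu_j$ sites in $(-\mu_j,\mu_j)$ are singly occupied. Exactly $\mu_j+\mu_i$ of the latter carry species $+$. So there are $\binom{2\mu_j}{j-i}$ such $X$, and this number is a unit.

Now add a box of rounded content $x$ to a subdiagram of $X$ with rounded measure $\nu$. Any other addable or removable box with the same rounded content belongs to the other partition. So, up to sign and an element of $1+\mm$, the factor in \eqref{eq:rec} is
\[
(2\xi_i)^{1-\nu(x)}\rho(\nu,x),\qquad \rho(\nu,x):=x(x+2p)\prod_{y\ne x}(x-y)^{-\nu(y)}.
\]
Here $\rho(\nu,x)$ is a unit, since $0<|2x|<\ell$ and $0<|x-y|<2\mu_j<\ell$. The exponents of $2\xi_i$ add up to $-Q=i-j$.

Adding $x$ multiplies $\rho(\nu,x')$ by $d^2/((d-1)(d+1))$ with $d=x'-x$, where vanishing factors are omitted. The square of this expression is even in $d$. Hence the product of the $\rho^2$ depends only on the initial measure and on the multiset of rounded contents added. By \eqref{eq:rounded} it is the same for all $X$; call it $\Gamma_{ij}$. The multisets \eqref{eq:rounded} are additive, so $\Gamma_{0j}=\Gamma_{0i}\Gamma_{ij}$. Take $\Gamma_j=\Gamma_{0j}$.
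\end{proof}

Put $A_i=a_{n_i}\eta^{2i}/\Gamma_i$. By \eqref{eq:bounds}, $A_i\in\OO$. Take \eqref{eq:system} for $n=n_j$ with $j\ge1$, and multiply it by $\eta^{2j}/\Gamma_j$. By \eqref{eq:bounds} and Lemma~\ref{lem:valuation}, the nonboundary terms now lie in $\mm$. Thus
\begin{equation}\label{eq:reduced}
\sum_{i=0}^j\binom{2\mu_j}{j-i}\mu_i^{2(j-i)}A_i\equiv0\pmod\mm\qquad(1\le j\le k_0).
\end{equation}
This unitriangular system has the solution
\[
A_i\equiv u_iA_0,\qquad u_i=(-1)^i\mu_0\,\mu_i^{2i-1}\binom{2\mu_0+i-1}i .
\]
To check this, note that
\[
\prod_{\substack{0\le r\le j\\ r\ne i}}(\mu_i^2-\mu_r^2)
=(-1)^{j-i}\,\frac{i!\,(j-i)!\,(\mu_i+\mu_j)!}{2\mu_i\,(\mu_i+\mu_0-1)!}.
\]
So the sum in \eqref{eq:reduced}, with $u_i$ in place of $A_i$, is a constant multiple of
\[
\sum_{i=0}^j\frac{\mu_i^{2j-2}}{\prod_{r\ne i}(\mu_i^2-\mu_r^2)}.
\]
This is a $j$th divided difference of a polynomial of degree $j-1$, and so it vanishes.

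Each $u_i$ is a unit, since $2\mu_0+i-1<\ell$. Also $A_0\equiv a_\Delta(0)$. We obtain a unit $u\in\Q(p)$ such that
\begin{equation}\label{eq:generic}
v\bigl(a_{M^2}-u\,\eta^{-2k_0}\bigr)>-2k_0 .
\end{equation}

\subsection{Specialization}

\begin{proof}[Proof of Proposition~\ref{prop:denom}]
The function $a_0$ is constant. Let $1\le r\le M$. By Lemma~\ref{lem:poles}, each pole of $a_{r^2}$ is a nonzero number $(t-2r)(t+2r)/4$ with $|t\pm2r|\le(r+1)^2<\ell^2$. The two factors differ by $4r$, which is prime to $\ell$. So every pole has valuation at most one. The pole of $\eta^{-1}$ has valuation one. Hence \eqref{eq:max} applies to \eqref{eq:generic} and \eqref{eq:bounds}, and gives
\[
v(a_{M^2}(0))=-2k_0,\qquad v(a_{r^2}(0))>-2k_0\quad(0\le r<M).
\]

Finally, consider the coefficients in \eqref{eq:mass}. Suppose that $|X\rangle\in\F_r$ has $\nu_X=\delta_M+\delta_{-M}$. Then it has $b_i=\max(|i|,M)-\max(|i|,r)$ boxes of content $i\in\Z$, and $Q=M-r=b_0$. The factors of $c_X(\sigma)$ that vanish at $r$ are $\pm(\sigma-r)$ and $\pm2(\sigma-r)$, and they cancel up to a sign and a power of $2$. At $\sigma=r$, every other factor is some $x+2p$ or a nonzero integer of absolute value at most $2M$. So $c_X(r)\in\OO$. The term $r=M$ in \eqref{eq:mass} is $a_{M^2}(0)$. Therefore $v(\Lambda_{M^2}(Z))=-2k_0<0$.
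\end{proof}

\section{The spectrum condition}\label{sec:spectrum}

Proposition~\ref{prop:denom} needs a weight $\Delta$ for which suitable primes exist. The vacuum block supplies one.

\begin{lem}\label{lem:start}
Suppose that
\begin{equation}\label{eq:nosquares}
Z=B^{\vac}+\sum_{j\text{ \rm nonsquare}}\gamma_jB_j^0,\qquad\gamma_j\in\Q,
\end{equation}
has bounded denominators. Then $\gamma_\Delta\ne0$ for some $\Delta$ such that $h\Delta$ is not a square.
\end{lem}

\begin{proof}
Suppose not. Choose a prime $\ell\ge5$ such that $Z$ is $\ell$-integral and $h$ is not a square modulo $\ell$, and let $v(\ell)=1$. Every $j\le\ell+1$ with $\gamma_j\ne0$ is the squarefree part of $h$ times a square prime to $\ell$. So it is a nonresidue, and $2\le j\le\ell$. For such $j$ and $|X|<\ell$, all denominators in \eqref{eq:rec} are units. Hence $B_j^0$ is integral through $z^{\ell+1}$.

Let $\beta_n$ be the coefficient of $z^n$ in $B^{\vac}$. We use Lemma~\ref{lem:vacuum}, including the fact that $\sum_{|\lambda|=n}\kappa_\lambda^2$ is an integer. For $n<\ell$, every term of $\beta_n$ is integral. For $n=\ell$, the nonintegral terms all have $d(\lambda)=1$, so $\beta_\ell-\frac12\sum\kappa_\lambda^2\in\OO$. Thus $\beta_\ell\in\OO$.

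For $n=\ell+1$, a partition with a hook of length $\ell$ is $(n)$ or $(1^n)$, or has $d(\lambda)=2$. Therefore
\[
\beta_{\ell+1}\equiv\Bigl(\frac12-\frac13\Bigr)\bigl(\kappa_{(n)}^2+\kappa_{(1^n)}^2\bigr)\pmod{\OO}.
\]
Both $(\ell+1)!\,\kappa_{(n)}$ and $(\ell+1)!\,\kappa_{(1^n)}$ are congruent modulo $\mm$ to $2p((2p)^\ell-2p)\equiv-8h$. So $v(\beta_{\ell+1})=-2$.

Comparing coefficients in \eqref{eq:nosquares} shows inductively that $\gamma_j\in\OO$ for $j\le\ell$. Since $\gamma_{\ell+1}=0$, the coefficient of $z^{\ell+1}$ in $Z$ then has valuation $-2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Suppose that $V$ has no primary vector of positive square weight. Then $V^{\sq}=0$ in Lemma~\ref{lem:split}. As $V\ne L(1,0)$, there is a primary vector $W$ of nonsquare weight $h$ with $(W,W)=1$. Write
\[
Y(W,z)W=\sum_{n\ge0}w_nz^{n-2h},\qquad w_n\in V_n .
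\]
Invariance of the form gives $w_0=(-1)^h\one$. Since $W$ is primary, $w=\sum w_n$ satisfies $L_kw=(L_0+(k-1)h)w$ for $k\ge1$. It follows that
\[
\Psi=w\otimes\exp\Bigl(p\sum_{n\ge1}\frac{J_{-n}}n\Bigr)\one
\]
is a $0$-chain in $V\otimes\sH$, with series $Z=(1-z)^{-2h}\sum_n(w_n,w_n)z^n$.

By invariance, $\sum_n(w_n,w_n)z^n$ is the expansion of $\pm z^{2h}(W,Y(W,1)Y(W,z)W)$. By locality, its product with $(1-z)^{2h}$ is a polynomial. So $(1-z)^{4h}Z$ is a polynomial.

The module $V\otimes\sH$ is an orthogonal sum of $\sA$ and copies of the irreducible modules $\F_{\sqrt j}$ with $j$ nonsquare. The projection of $\Psi$ to each summand is determined by its top component. Hence $Z$ has the form \eqref{eq:nosquares}, with complex coefficients $\gamma_j$.

Apply to all coefficients a $\Q$-linear map $\C\to\Q$ that fixes $1$. The series $B^{\vac}$ and $B_j^0$ are unchanged. We obtain a series of the form \eqref{eq:nosquares}, again denoted by $Z$, with $(1-z)^{4h}Z\in\Q[z]$. It has bounded denominators.

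The right side of \eqref{eq:nosquares} exhibits $Z$ as the series of a $0$-chain. Computing masses with this chain gives
\[
\Lambda_j(Z)=\gamma_j\quad(j\text{ nonsquare}),\qquad \Lambda_{M^2}(Z)=\frac{\kappa_{(M^M)}^2}{M+1}.
\]
By Lemma~\ref{lem:start} and \eqref{eq:mass}, $a_\Delta(0)\ne0$ for some $\Delta$ such that neither $\Delta$ nor $h\Delta$ is a square. By quadratic reciprocity and Dirichlet's theorem, there are infinitely many primes $\ell$ modulo which $\Delta$ is a square and $h$ is not. Proposition~\ref{prop:denom} gives such a prime, and $0<M<\ell/4$, for which $\Lambda_{M^2}(Z)$ is not $\ell$-integral. But $M+1$ and all hook lengths of $(M^M)$ are less than $\ell$. This contradiction proves the theorem.
\end{proof}

\section{Rigidity and the final classification}\label{sec:final}

\subsection{One irreducible summand}

\begin{prop}\label{prop:rigid}
Suppose that $V$ is simple and that a nonisotropic primary vector $W$ generates $L(1,n^2)$ for some $n\ge1$. Then $V$ is completely reducible as an $L(1,0)$-module.
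\end{prop}

\begin{proof}
Let $\mathcal B\supset E$ be as in Proposition~\ref{prop:core}. Then $\mathcal B^G=\C$, because $V_0=\C\one$. In a simple vertex operator algebra, $Y(a,z)b\ne0$ whenever $a,b\ne0$ \cite[Proposition~11.9]{DL}. So a product of nonzero $G$-stable ideals of $\mathcal B$ is nonzero. The minimal primes of $\mathcal B$ are $G$-stable, and some product of them vanishes. Hence $\mathcal B$ is a domain.

Since $\mathcal B^G=\C$, Luna's slice theorem \cite{Luna} shows that $\operatorname{Spec}\mathcal B$ retracts equivariantly onto its unique closed orbit $G/H$, where $H$ is reductive. Thus $\C[G/H]\subset\mathcal B$, and $V\supset V_{A_1}^H$.

If $H=G$, there is an equivariant algebra homomorphism $\mathcal B\to\C$. It kills $E$, so $1\notin E\cdot E$. This contradicts $W_{2n^2-1}W=\pm(W,W)\one\ne0$. Therefore $H$ is finite, a maximal torus, or the normalizer of a maximal torus.

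Suppose that $H$ is finite. By Proposition~\ref{prop:orbifolds}(i), $V$ is a sum of $V_{A_1}^H$-submodules of twisted $V_{A_1}$-modules. Twisted modules for finite-order automorphisms of $V_{A_1}$ are sums of Fock modules with real charges. These are unitary for the Virasoro algebra, and the assertion follows.

In the other two cases $V\supset M(1)^+$. Suppose that $V=U\perp U'$, where $U$ is a sum of irreducible $M(1)^+$-modules and $U'$ has lowest weight $d\ge1$. This holds initially with $U=M(1)^+$. We apply Proposition~\ref{prop:orbifolds}(ii) to $U'_d$. If $d\ge2$, then $y$ acts as a scalar. If $d=1$, then $(y-3)(y+6)=0$. So $U'_d$ is a sum of one-dimensional modules for the Zhu algebra.

By Proposition~\ref{prop:orbifolds}(iii), $U'_d$ generates a sum of irreducible modules. The form is nondegenerate on this sum, because it is nondegenerate on $U'_d$. Add the sum to $U$ and repeat. We find that $V$ is a sum of copies of $M(1)^\pm$ and Fock modules with integral weights. Each of these is completely reducible over $L(1,0)$.
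\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algebras in (i) are fixed points of groups of unitary automorphisms of lattice algebras, so they are unitary \cite{CKLW}. Unitarity implies (iii). Under (iii), every primary vector generates an irreducible module, and the form is nondegenerate on each $P_j$. So (iii) implies (iv).

Assume (iv). In the first alternative, Theorem~\ref{thm:spectrum} gives $V=L(1,0)$. In the second, Proposition~\ref{prop:rigid} and Theorem~\ref{thm:CGG} give (i). Thus (i)--(iv) are equivalent.

Next we show that (i) implies (v). For a lattice whose generator has norm $2k$, the series $\sum N_jq^j$ of $V_L$ and $V_L^+$ are
\[
\sum_{r\in\Z}q^{kr^2}\qquad\text{and}\qquad\sum_{r\ge0}(-1)^rq^{r^2}+\sum_{r\ge1}q^{kr^2}.
\]
For $V_L$ with $k\in\{1,4\}$, and for $V_L^+$ with $k=1$, we have $m_1\ne0$ and $N_2=0$. For the other $V_L$ and for $M(1)$, we have $n=1$ and $m_2=1$. For the other $V_L^+$ and for $M(1)^+$, we have $n=2$ and $m_3\le1$. For $A_4,S_4,A_5$, the pair $(n,m_{n+1})$ is $(3,1)$, $(4,0)$, $(6,0)$ respectively \cite[Section~4]{Xu}. For $L(1,0)$ there is no $n$.

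Finally, assume (v); we prove (iv). We may suppose that $V^{\sq}\ne0$. Its lowest weight is $n^2$, where $n\ge1$ is least with $m_n\ne0$.

Suppose that $m_{n+1}\le1$. Choose a nonisotropic vector $W$ of weight $n^2$ in $V^{\sq}$. It is primary. Let $R$ be the maximal proper submodule of the Virasoro module that it generates. Then $R$ is orthogonal to that module, so $R\subset R^\perp$, and $V/R^\perp$ is the contragredient of $R$. If $R\ne0$, both $R$ and $V/R^\perp$ have $L(1,(n+1)^2)$ as a composition factor. This contradicts $m_{n+1}\le1$, so $R=0$.

Suppose instead that $m_1\ne0$ and $N_2=0$. Choose $W\in V_1$ with $W_1W=\one$. It is primary and nonisotropic, and it generates a Heisenberg algebra. The vector $\omega-\frac12W_{-1}W$ is killed by $L_1$ and $L_2$. It therefore lies in $P_2$, which is zero by Lemma~\ref{lem:split}. So $M(1)$ is a conformal subalgebra of $V$, and $W$ generates $L(1,1)$.
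\end{proof}

\begin{cor}\label{cor:rational}
If $V$ is simple and has the character of an algebra in Theorem~\ref{thm:main}\textnormal{(i)}, then $V$ belongs to that list. In particular, a strongly rational algebra with $c=\widetilde c=1$ is one of $V_L$, $V_L^+$, $V_{A_1}^{A_4}$, $V_{A_1}^{S_4}$, $V_{A_1}^{A_5}$.
\end{cor}

\begin{proof}
Condition (v) depends only on the character, which proves the first assertion. By the character reduction of Kiritsis and Dong--Jiang \cite[Theorem~3.2]{Xu}, a strongly rational algebra with $c=\widetilde c=1$ has the character of one of the five families named. The other three algebras in the list are not rational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nets}]
By \cite{HT2}, the $L_0$-eigenspaces of a conformal net are finite dimensional. By \cite[Theorem~A]{HT1}, its finite-energy vectors then form a unitary vertex operator algebra of CFT type, with the same Virasoro action. Theorem~\ref{thm:spectrum} gives the spectrum condition. The nets satisfying this condition are exactly the stated ones, by \cite[Theorem~4.6]{FXu}.
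\end{proof}

\begin{rmk}
The proof of Theorem~\ref{thm:spectrum} uses no result from a recent preprint. Theorem~\ref{thm:main} also uses the statements quoted in Section~\ref{sec:conv} from \cite{ALY,CGG,CM,Xu,XuA5}. We have not determined whether condition \textnormal{(v)} can be replaced by the growth bound $\limsup_n n^{-1/2}\log\dim V_n\le\pi\sqrt{2/3}$.
\end{rmk}

\end{document}
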